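\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\setR}{{\mathbb R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{\bf A functional formulation of trapping and Eardley's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the region filled by the outer trapped surfaces of a spacetime through a cone of functions, the causal functions $f$ with $\Box f\leq 0$. For every globally hyperbolic spacetime of dimension four to eight with noncompact Cauchy hypersurfaces and satisfying the null energy condition, we prove that the boundary of this region is ruled by future inextendible null geodesics and obeys the area law. Eardley conjectured that this boundary is the event horizon. We prove the conjecture, without symmetry, for black holes which settle down to a non-degenerate horizon and for black holes inside which all null rays reconverge. An extremal example shows that it fails without some further hypothesis. The same cone shows that the existence of outer trapped surfaces survives $C^0$-small perturbations of the metric which respect the energy condition.
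\end{abstract}

\section{Introduction}

The event horizon of a black hole depends on the whole future of the spacetime, whereas an outer trapped surface can be recognized on a single spacelike hypersurface. Under the usual hypotheses, such surfaces lie behind the event horizon \cite{HE,Wald}. On a given hypersurface they fill a region bounded by the apparent horizon \cite{KH,AM,Eich}. This region persists at later times \cite{AMMS}, but it depends on the slicing and is in general smaller than the black hole. In 1998, Eardley considered its union over all slicings and conjectured that the boundary of this union is the event horizon \cite{Eard}. For Vaidya spacetimes, the conjecture was tested numerically in \cite{SK} and proved by Ben-Dov \cite{BD}. The analogous statement for surfaces with both null expansions negative is false \cite{BenSen}. Beyond spherical symmetry we know of no result, not even a proof that the boundary is null.\\

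Our purpose is to determine this boundary in general. We show that it is always a horizon obeying the area law. It can differ from the event horizon only if the black hole contains null rays which never reconverge and never meet an outer trapped surface. We exclude such rays in two situations, one of which covers the black holes settling down to a subextremal Kerr--Newman solution. They do occur in an extremal black hole, where the conjecture is false.

The formulation in terms of a cone is modelled on the work of Franco and Eckstein \cite{FE}. They replace causal curves by the cone of causal functions, which they characterize by the inequality $\J[D,f]\leq0$, linear in $f$. We replace trapped surfaces by a smaller cone, obtained by adding a second linear inequality, $\Box f\leq 0$. For the indicator function of the future of a horizon, this inequality is a weak form of the area theorem, whose nonsmooth theory is developed in \cite{CDGH,Ming}. Linearity gives us a maximum principle proved with test functions, and it lets us pass to limits of horizons without any control on their regularity. To construct elements of the cone, we use the existence theorem of Andersson--Metzger and Eichmair with artificial barriers, in the spirit of Gromov's dichotomy between minimal hypersurfaces and mean convex exhaustions \cite{Grom}. We then propagate the resulting surfaces backwards, as numerical event horizon finders do \cite{Lib}.

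The cone involves no derivative of the metric. As a consequence, trapping is stable in the $C^0$ topology, although it is a condition on first derivatives. The closest results known to us are the stability of timelike Ricci bounds under uniform convergence \cite{MRS}, and a version of Penrose's theorem for continuous metrics \cite{CMM}, in which a synthetic trapping condition is assumed for the rough metric itself.

Section \ref{dom} introduces trapped domains and collects some tools from causality theory. In Section \ref{cone} we define the cone and prove the structure theorem for the trapped region. Section \ref{bh} treats Eardley's conjecture, and Section \ref{stab} the stability under uniform perturbations. Two computations are postponed to the Appendix.

\section{Trapped domains}\label{dom}

All spacetimes $(M,g)$ are smooth, connected, time-oriented and globally hyperbolic, of dimension $n$ and signature $(-,+,\dots,+)$. A temporal function is a smooth function with past-directed timelike gradient. It is Cauchy if it maps every inextendible causal curve onto $\setR$. A \emph{slice} is a smooth spacelike Cauchy hypersurface. Cauchy temporal functions exist, and every slice is the zero set of one of them \cite{BS05,BS06}. We will often use that the causal relation is closed, and that $J^+(K)\cap J^-(\Sigma)$ is compact when $K$ is compact and $\Sigma$ is a slice.

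\begin{defn}
A spacetime is \emph{admissible} if $4\leq n\leq 8$, its slices are noncompact, and $\Ric(\ell,\ell)\geq0$ for every null vector $\ell$.
\end{defn}

\begin{defn}
A \emph{domain} is a nonempty compact submanifold $\Omega$ of a slice $\Sigma$, of codimension zero in $\Sigma$ and with smooth boundary. We denote by $\theta$ the expansion of $\partial\Omega$ along $N+\nu$, where $N$ is the future unit normal of $\Sigma$ and $\nu$ is the outward unit normal of $\Omega$.
\begin{itemize}
\item The domain is \emph{trapped} if $\theta<0$. Its boundary is then an \emph{outer trapped surface}.
\item The \emph{trapped region} $\T$ is the union of all trapped domains, in all slices.
\item A point $p\in I^-(\Sigma)$ is \emph{enclosed} by $\Omega$ if $J^+(p)\cap\Sigma$ lies in the interior of $\Omega$.
\end{itemize}
\end{defn}

The points enclosed by a given domain form an open set. In an admissible spacetime, $\T$ is also the union of the outer trapped surfaces themselves, even if one requires every component of their outside to be unbounded (Lemma \ref{drill}). So it is the region considered by Eardley.

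We need one result from elliptic theory, which is the reason for the bound $n\leq8$.

\begin{thm}[\cite{AM,Eich}, see {\cite[Theorem 3.3]{AEM}}]\label{mots}
Let $E_-$ and $E_+$ be domains in a slice $\Sigma$ of an admissible spacetime, with $E_+$ connected and containing $E_-$ in its interior. Let $\psi\in C^\infty(\Sigma)$ satisfy $\theta<\psi$ on $\partial E_-$ and $\theta>\psi$ on $\partial E_+$. Then there is a domain $E$ with $E_-\subset E\subset E_+$ and $\theta=\psi$ on $\partial E$.
\end{thm}

The references treat $\psi=0$ on a connected region between two barriers, for an arbitrary metric $\bar g$ and an arbitrary symmetric tensor $k$ in the role of second fundamental form. The general case follows by replacing $k$ with $k-\psi\bar g/(n-2)$, and by adding to $E$ the components of $E_+\setminus E_-$ which do not reach $\partial E_+$.

\begin{lemma}\label{cutoff}
If $p'\ll p$, there is a smooth function $h\geq0$ on $M$, supported in $I^+(p')$, whose gradient is everywhere past-directed timelike or zero, and such that $h(p)>0$ and $dh(p)\neq0$.
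\end{lemma}

\begin{proof}
The open set $I^+(p')$ is globally hyperbolic, so it has a Cauchy temporal function $\tau$ with $\tau(p)=1$. Put $h=\chi(\tau)$, where $\chi$ is smooth, nondecreasing, zero on $(-\infty,0]$, and $\chi'(1)>0$. If $q\in\partial I^+(p')$, a future timelike curve issuing from $q$ is past inextendible in $I^+(p')$, so it contains a point $q'$ with $\tau(q')<0$. Then $h$ vanishes on $I^-(q')\cap I^+(p')$, and $I^-(q')$ is a neighbourhood of $q$. Hence $h$ extends smoothly by zero.
\end{proof}

\begin{lemma}\label{enclosed}
A point enclosed by a trapped domain belongs to $\T$.
\end{lemma}

\begin{proof}
Let $p$ be enclosed by $\Omega\subset\Sigma=\{t=0\}$, with $t$ Cauchy temporal. Choose $p'\ll p$ still enclosed, take $h$ from Lemma \ref{cutoff}, and put $t'=t+\lambda h$ with $\lambda=-t(p)/h(p)>0$. This function is temporal. It is Cauchy, since $t'\geq t$ with equality where $t<t(p')$. The slice $\Sigma'=\{t'=0\}$ contains $p$ and coincides with $\Sigma$ outside $J^+(p')$. So $\Sigma'\setminus(\Sigma\setminus\Omega)$ is compact, contains $p$, and coincides with $\Omega$ near its boundary.
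\end{proof}

A \emph{future set} of an open set $V\subset M$ is an open set $F\subset V$ which future timelike curves in $V$ cannot leave. Future causal curves in $V$ cannot leave it either. Its boundary in $V$ is locally an achronal Lipschitz graph, hence has measure zero, and the support of $1-\one_F$ in $V$ is $V\setminus F$.

\begin{lemma}\label{compact}
Let $V_j$ be increasing open sets with union $V$, let $g_j\to g$ locally uniformly on $V$, with compatible time orientations, and let $F_j$ be a future set of $V_j$ for $g_j$. Along a subsequence, there is a future set $F$ of $V$ such that:
\begin{itemize}
\item every compact subset of $F$ lies in $F_j$ for large $j$,
\item a point having a fixed neighbourhood in $F_j$ for all large $j$ belongs to $F$,
\item $\one_{F_j}\to\one_F$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
Extract a subsequence such that the closed sets $V\setminus F_j$ converge in the sense of Kuratowski, and let $F$ be the complement of the limit. The first two properties follow. Suppose that $q\ll q'$ in $V$ and $q'\notin F$. Then $q'$ is a limit of points outside $F_j$, and for large $j$ these are reached from $q$ by $g_j$-timelike curves in $V_j$. So $q\notin F_j$ for large $j$, and $q\notin F$. This shows that $F$ is a future set and that the convergence holds outside $\partial F$.
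\end{proof}

\section{Causal functions and the trapped region}\label{cone}

We now introduce the cone and prove that it determines $\T$. Integrals are taken with respect to the volume of $g$, and $\Box=\dv\nabla$. Relations between measurable functions hold almost everywhere.

\begin{defn}\label{defcone}
For an open set $V\subset M$, the cone $\C(V)$ consists of the real functions $f\in L^\infty(V)$ such that:
\begin{enumerate}
\item[$(a)$] $\int f\dv X\leq0$ for every smooth vector field $X$ with compact support in $V$ and with values in the closed future cone,
\item[$(b)$] $\int f\,\Box\varphi\leq0$ for every nonnegative $\varphi\in C_c^\infty(V)$.
\end{enumerate}
A future set $F$ of $V$ is \emph{expanding} if $\one_F\in\C(V)$.
\end{defn}

Axiom $(a)$ says that $f$ is causal. For smooth $f$ on a spin manifold, it is equivalent to the operator inequality of \cite{FE}. The indicator function of any future set satisfies it. If $F=\{u>0\}$, where $L=-\nabla u$ is a future null vector field, then $\Box\one_F=-(\dv L)\,\delta(u)$, and $\dv L$ is the expansion of $\partial F$. So axiom $(b)$ is the area law in the sense of distributions. The cone is convex, contains the constants, and is closed under bounded convergence almost everywhere.

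\begin{defn}
A nonempty compact set $K$ is \emph{$\C$-trapped} if every $f\in\C(M)$ with $f\leq1$ which equals $1$ on $I^+(K)$ also equals $1$ on a neighbourhood of $K$.
\end{defn}

This definition mentions neither surfaces nor slices. The following theorem shows that it recovers the trapped region, and describes the boundary of that region.

\begin{thm}\label{main}
Let $(M,g)$ be admissible. Then:
\begin{enumerate}
\item $\T$ is the union of the $\C$-trapped compact sets.
\item $\T$ is an expanding future set of $M$. Its boundary, if nonempty, is an achronal Lipschitz hypersurface, each point of which is the initial point of a future inextendible null geodesic contained in $\partial\T$.
\item Every point outside $\T$ lies on the boundary of an expanding future set which contains $\T$.
\end{enumerate}
\end{thm}

The proof occupies the remainder of the section. We begin with two uniqueness properties of the cone. No energy condition is needed before Proposition \ref{exist}.

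\begin{lemma}\label{back}
Let $\Sigma$ be a slice, $p'\in I^-(\Sigma)$, and let $V$ be an open set containing $J^+(p')\cap J^-(\Sigma)$. If $f\in\C(V)$ equals $1$ near $J^+(p')\cap\Sigma$, then $f=1$ on $I^+(p')\cap I^-(\Sigma)$.
\end{lemma}

\begin{proof}
Write $\Sigma=\{t=0\}$. Let $p\in I^+(p')\cap I^-(\Sigma)$ and take $h$ from Lemma \ref{cutoff}. Choose $\delta>0$ such that $t(p)<-\delta$ and $f=1$ near $J^+(p')\cap\{-\delta\leq t\leq0\}$. Let $\eta(t)\geq0$ be smooth, equal to $1$ for $t\leq-\delta$ and to $0$ for $t\geq0$. Since $f=1$ near the support of $h\nabla\eta$, axiom $(b)$ with $\varphi=h\eta$ gives
\[
\int f\dv X\geq0,\qquad X=-\eta\nabla h .
\]
The field $X$ takes its values in the closed future cone and is timelike near $p$. For any smooth field $Y$ supported near $p$, axiom $(a)$ applies to $X\pm\eps Y$ for small $\eps$, and gives $\int f\dv Y=0$. So $f$ is locally constant on the connected set $I^+(p')\cap I^-(\Sigma)$, and it equals $1$ near $\Sigma$.
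\end{proof}

\begin{lemma}\label{carl}
Let $f\in\C(V)$ with $f\leq1$, and let $A$ be the support of $1-f$. Let $t$ be temporal, and let $u\in C^\infty(V)$ be such that $L=-\nabla u$ is future null with $\dv L<0$. Suppose that, for some $t_1<t_2$ and $\delta>0$, the set
\[
A_\delta=A\cap\{t_1\leq t\leq t_2,\ u\geq-\delta\}
\]
is compact and contained in $\{u\leq0\}$. Then $u<0$ on $A\cap\{t_1<t<t_2\}$.
\end{lemma}

\begin{proof}
Let $\chi(t)=\exp\big(-1/((t-t_1)(t_2-t))\big)$ on $(t_1,t_2)$, extended by zero. Near both ends, $\chi''$ is positive and $|\chi'|/\chi''\to0$. Since $g(\nabla t,\nabla t)<0$, there are constants $c,C>0$ such that, on $A_\delta$,
\[
\Box\chi=\chi''g(\nabla t,\nabla t)+\chi'\,\Box t\leq C\chi,\qquad \dv L\leq-c .
\]
Choose $0<\delta'\leq\delta$ with $\delta'^2<c/C$, and let $\psi(u)=\exp(-1/(u+\delta'))$ for $u>-\delta'$, extended by zero. Put $\varphi=\psi\chi$ and $X=\psi'\chi L$. From $Lu=0$ and $\Box u=-\dv L$ we get
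\[
\Box\varphi+2\dv X=\psi'\chi\dv L+\psi\,\Box\chi .
\]
The supports of $\varphi$ and $X$ meet $A$ only in $A_\delta$. After multiplication by a cut-off equal to $1$ near $A_\delta$, we may therefore use them in $(b)$ and $(a)$. With $w=1-f\geq0$, this gives
\[
0\leq\int w\,(\Box\varphi+2\dv X)\leq\int w\,\chi\,(C\psi-c\psi').
\]
For $-\delta'<u\leq0$ we have $c\psi'\geq c\psi/\delta'^2>C\psi$. Hence $w=0$ on the open set $\{t_1<t<t_2,\ u>-\delta'\}$, which is thus disjoint from $A$.
\end{proof}

\begin{prop}\label{trap}
Let $\Omega$ be a trapped domain and $V$ an open neighbourhood of $\Omega$. If $f\in\C(V)$ satisfies $f\leq1$ and equals $1$ on $I^+(\Omega)\cap V$, then $f=1$ near $\Omega$.
\end{prop}

\begin{proof}
Let $\Omega\subset\Sigma=\{t=0\}$, and let $z$ be the signed distance to $\partial\Omega$ in $\Sigma$, positive outside. For small $\delta$ and $s$, the null geodesics with initial velocity $N+\nabla z$ on $\{|z|<2\delta\}$, restricted to $|t|<2s$, foliate an open set $V'\subset V$. Extend $-z$ to a function $u$ constant along them. Then $L=-\nabla u$ is their velocity, and $\dv L=\theta$ on $\partial\Omega$. So we may assume that $\dv L<0$ on $V'$. We may also assume that $J^+(\Omega)\cap\{t\leq s\}\subset V$.

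The set $\{u>0,\ t>0\}$ lies in $I^+(\Omega)$. Hence Lemma \ref{carl} applies on $V'$ with $t_1=s/2$ and $t_2=s$. It shows that $f=1$ near the points of $\{u=0\}$ on the slice $\Sigma'=\{t=3s/4\}$. Every other point of $J^+(\Omega)\cap\Sigma'$ lies in $I^+(\Omega)$, so $f=1$ near $J^+(\Omega)\cap\Sigma'$. If $p\in\Omega$ and $p'\ll p$ is close enough to $p$, Lemma \ref{back} applies to $p'$ and $\Sigma'$, and gives $f=1$ near $p$.
\end{proof}

A \emph{null ray} is an achronal, future inextendible null geodesic with an initial point $p$. It contains no point conjugate to $p$, so the sheet of the light cone of $p$ containing it is smooth along it, away from $p$. We say that the ray \emph{reconverges} if the expansion of this sheet is negative at some point of the ray.

\begin{prop}\label{rays}
Let $F$ be an expanding future set of $M$. Every $p\in\partial F$ is the initial point of a null ray which lies in $\partial F$ and does not reconverge.
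\end{prop}

\begin{proof}
Let $t$ be Cauchy temporal and $j>t(p)$. If $J^+(p)\cap\{t=j\}$ were contained in $F$, the same would hold for some $p'\ll p$, and Lemma \ref{back} would give $p\in F$. So there is a causal curve from $p$ to a point of $\{t=j\}\setminus F$. It lies in $\overline F\setminus F=\partial F$, which is achronal, so it is a null geodesic. A limit of the initial directions as $j\to\infty$ gives a null ray $\gamma\subset\partial F$.

Suppose that the cone has negative expansion at $q\in\gamma$, and normalize $t(q)=0$. Near $q$, the cone meets $\{t=0\}$ in a smooth surface whose inner side lies in $I^+(p)$. Bend this surface inwards by a small multiple of the squared distance to $q$. The new surface $\sigma$ has the same tangent plane at $q$ and still has negative expansion there. Both $\sigma\setminus\{q\}$ and its inner side lie in $I^+(p)\subset F$.

Construct $u$ from $\sigma$ as in the previous proof, on a thin tube around a short piece of $\gamma$. For $t\geq0$, a point of the tube with $u\geq0$ lies either on $\gamma$ or on a generator starting in $F$. So for small $0<t_1<t_2$, the set $\{u\geq0,\ t_1\leq t\leq t_2\}\setminus F$ is a segment of $\gamma$. After narrowing the tube, the corresponding set with $u\geq-\delta$ stays away from its lateral boundary for small $\delta$, and is therefore compact. Lemma \ref{carl}, applied to $\one_F$, gives $u<0$ on the interior of this segment. This is absurd, since $u=0$ on $\gamma$.
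\end{proof}

We turn to the construction of elements of the cone.

\begin{prop}\label{exist}
Let $(M,g)$ be admissible, $\Sigma$ a slice, and $K$ a nonempty compact subset of $V=I^-(\Sigma)$. There is an expanding future set $F$ of $V$ which contains $I^+(K)\cap V$ and has the following property: if $K\subset F$, then every point of $F$ is enclosed by a trapped domain of $\Sigma$, and in particular $F\subset\T$.
\end{prop}

\begin{proof}
Let $Z=J^+(K)\cap\Sigma$. Let $U_i$ be relatively compact open neighbourhoods of $Z$ in $\Sigma$ whose closures decrease to $Z$, and let $Q_i$ be a compact exhaustion of $\Sigma$. For each $i$, choose a domain $E_-\subset U_i$ containing $Z$ in its interior, and a connected domain $E_+$ containing $\overline{U_i}\cup Q_i$ in its interior. Put
\[
\psi_i=-\tfrac1i+\beta_--\beta_+ ,
\]
where $\beta_\pm\geq0$ are smooth, $\beta_-$ is supported in $U_i$, and $\beta_+$ is supported outside $\overline{U_i}\cup Q_i$. If $\beta_\pm$ is large enough on $\partial E_\pm$, Theorem \ref{mots} applies. It gives a domain $E_i$ containing $Z$ in its interior, with
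\begin{equation}\label{theta}
\theta\geq-\tfrac1i\ \text{ on }\partial E_i\cap Q_i,\qquad \theta<0\ \text{ on }\partial E_i\setminus U_i .
\end{equation}

Let $F_i$ be the set of points enclosed by $E_i$. It is a future set of $V$ containing $J^+(K)\cap V$. Let $F$ be a limit given by Lemma \ref{compact}, so that $F\supset I^+(K)\cap V$. For a nonnegative $\varphi\in C_c^\infty(V)$, the first inequality in \eqref{theta} and Lemma \ref{area} of the Appendix give $\int_{F_i}\Box\varphi\leq C_\varphi/i$ for large $i$. Hence $F$ is expanding.

Suppose that $K\subset F$, and let $K'\subset F$ be a compact neighbourhood of $K$. For large $i$ we have $K'\subset F_i$, so $I^+(K')\cap\Sigma$ lies in the interior of $E_i$. This is a fixed neighbourhood of $Z$, so it contains $U_i$ for large $i$. By \eqref{theta}, $E_i$ is then trapped. Every point of $F$ belongs to $F_i$ for large $i$, and Lemma \ref{enclosed} gives $F\subset\T$.
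\end{proof}

\begin{prop}\label{alt}
Let $(M,g)$ be admissible and $K$ compact with $K\not\subset\T$. Then there is an expanding future set $F$ of $M$ with $I^+(K)\subset F$ and $K\not\subset F$.
\end{prop}

\begin{proof}
Let $t$ be Cauchy temporal. For large $j$, Proposition \ref{exist} gives an expanding future set $F_j$ of $\{t<j\}$ which contains $I^+(K)\cap\{t<j\}$. It does not contain $K$, since $K\not\subset\T$. A limit given by Lemma \ref{compact} has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Trapped domains are $\C$-trapped by Proposition \ref{trap}, and $\C$-trapped sets lie in $\T$ by Proposition \ref{alt}. This proves the first assertion.

Fix a Cauchy temporal function $t$. For a trapped domain $\Omega$ and large $j$, apply Proposition \ref{exist} to $K=\Omega$ and $\Sigma=\{t=j\}$. The resulting set $F$ contains $\Omega$ by Proposition \ref{trap}, so
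\[
J^+(\Omega)\cap\{t<j\}\subset F\subset\T .
\]
Hence $\T$ is a future set, and each of its points is enclosed by a trapped domain. Suppose that $\T\neq\emptyset$. We can then cover $\T$ by countably many open sets $W_i$, where $W_i$ consists of the points enclosed by a trapped domain $\Omega_i$.

Put $K_j=\Omega_1\cup\dots\cup\Omega_j$, and choose $t_j\uparrow\infty$ with $t<t_j$ on $K_j$. Let $F_j$ be given by Proposition \ref{exist} for $K_j$ and $\{t=t_j\}$. Proposition \ref{trap} gives $K_j\subset F_j$, hence $F_j\subset\T$. For $i\leq j$, Lemma \ref{back}, applied to the slice containing $\Omega_i$ and to the points $p'\in W_i$, gives $W_i\subset F_j$. So $\one_{F_j}\to\one_\T$ pointwise, and $\T$ is expanding. With Proposition \ref{rays}, this proves the second assertion.

If $p\notin\T$, repeat the construction with $K_j\cup\{p\}$ in place of $K_j$, or with $\{p\}$ alone if $\T$ is empty. As before, $F_j$ contains $K_j$ and $W_1,\dots,W_j$. It contains $I^+(p)\cap\{t<t_j\}$. It does not contain $p$, since otherwise $p\in F_j\subset\T$. A limit $F$ is expanding, contains $\T\cup I^+(p)$, and does not contain $p$. So $p\in\partial F$.
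\end{proof}

Two features of the proof deserve a comment:
\begin{itemize}
\item No asymptotic condition was used. The outer barrier is artificial, and its effect disappears because it recedes to infinity.
\item The late slices of a single Cauchy foliation suffice to enclose every point of $\T$, and Lemma \ref{enclosed} modifies them only in a compact set. So if the spacetime has an asymptotically flat Cauchy foliation, allowing only asymptotically flat slices does not change $\T$.
\end{itemize}

\section{Trapping in black hole spacetimes}\label{bh}

We now compare $\partial\T$ with the event horizon. From asymptotic flatness we retain only the following property.

\begin{defn}
An \emph{exterior} is an open set $\D=I^-(\D)$ such that, for every compact set $K$ meeting $\D$, some future complete null geodesic starts on $K$ and stays in $J^+(K)\setminus I^+(K)$. The \emph{black hole} is the future set $\B=M\setminus\overline\D$, and the \emph{event horizon} is $\partial\B$.
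\end{defn}

For $\D=I^-(\mathcal I^+)$, this is the property on which the classical proof of the invisibility of trapped surfaces rests \cite[Section 9.2]{HE}, \cite[Section 12.2]{Wald}. Eardley's conjecture holds when $\T=\B$.

\begin{defn}\label{settle}
The black hole \emph{settles down to a non-degenerate horizon} if there are a Cauchy temporal function $t$, a closed manifold $S$, possibly disconnected, and an embedded region $\R=[t_0,\infty)\times[-1,1]\times S$ with coordinates $(t,r,x)$, such that:
\begin{enumerate}
\item[$(a)$] Each level of $t\geq t_0$ is the union of a domain bounded by $\{r=-1\}$, of its intersection with $\R$, which is an outer collar of this domain, and of a subset of $\D$. For each $\eta>0$, the points of $\R$ with $r\geq\eta$ and $t$ large enough lie in $\D$.
\item[$(b)$] As $t\to\infty$, the metric converges in $C^1$, uniformly on the collar, to a smooth Lorentzian metric $g_\infty$ which is independent of $t$ and for which $t$ is temporal.
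\item[$(c)$] For $g_\infty$, the surfaces of constant $t$ and constant $r<0$ have negative outward expansion. On $\{r=0\}$, the vector $\nabla r$ is future null and $\partial_r g_\infty^{rr}>0$.
\end{enumerate}
\end{defn}

Condition $(c)$ holds on a thin collar around the horizon of every subextremal Kerr--Newman metric, after an affine change of $r$. Indeed, in ingoing coordinates $v-r$ is temporal there, $g^{rr}=\Delta/(r^2+a^2\cos^2\vartheta)$ has a simple zero at $r_+$, and the coordinate spheres just inside are trapped. Nothing is assumed about the deep interior or about the rate of convergence.

\begin{thm}\label{eardley}
Let $(M,g)$ be admissible, with an exterior $\D$. Then $\T\subset\B$, and every point of $\B\setminus\T$ is the initial point of a null ray which stays in $\B\setminus\T$ and does not reconverge. Moreover, $\T=\B$ in each of the following cases:
\begin{enumerate}
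\item every null ray in $\B$ reconverges,
\item the black hole settles down to a non-degenerate horizon.
\end{enumerate}
In these cases, every point of $\B$ lies on an outer trapped surface, and the boundary of the trapped region is the event horizon.
\end{thm}

\begin{proof}
If a trapped domain $\Omega$ met $\D$, there would be a complete null geodesic in $J^+(\Omega)\setminus I^+(\Omega)$, starting on $\partial\Omega$ along $N+\nu$. By the Raychaudhuri equation it would have a focal point, and would then enter $I^+(\Omega)$. So $\T\cap\D=\emptyset$, and $\T\subset\B$ because $\T$ is open.

Let $p\in\B\setminus\T$. By Theorem \ref{main}, $p$ lies on the boundary of an expanding future set $F\supset\T$. Proposition \ref{rays} gives a null ray $\gamma\subset\partial F$ from $p$ which does not reconverge. It avoids $\T$, and it stays in the future set $\B$. This proves the general assertion and the first case.

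In the second case, we exclude $\gamma$ by the red-shift effect. Parametrize it by $t$. For each $\eta\in(0,1)$ and all large $t$, the surface $\{r=-\eta\}$ bounds a trapped domain, by $C^1$ convergence. Since $\gamma$ avoids $\T$ and $\D$, it eventually stays in $\R$, and $r\to0$ along it. Its velocity is bounded because $t$ is temporal for $g_\infty$, and its acceleration is bounded by the geodesic equation. Hence $\dot r\to0$. The null vectors of $g_\infty$ tangent to $\{r=0\}$ are the multiples of $\ell=\nabla r$, so $\dot\gamma-\ell/\ell(t)\to0$.

On $\{r=0\}$ we have $(\partial_rg_\infty)(\ell,\ell)=-\partial_rg_\infty^{rr}<0$. Therefore there are $c,\eta>0$ and $t_1$ such that
\[
(\partial_rg)(\dot\gamma,\dot\gamma)\leq-c
\]
for $t\geq t_1$, at all the points obtained from $\gamma(t)$ by increasing $r$ by at most $\eta$. Increasing $t_1$, we may assume that for $t\geq t_1$ we have $|r|<\eta/2$ on $\gamma$, and that the points with $r\geq\eta/2$ lie in $\D$.

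Let $\tilde\gamma(t)$ be obtained from $\gamma(t)$ by increasing $r$ by $\rho(t)=\rho_0e^{\kappa(t-t_1)}$, where $0<\kappa\leq1$. As long as $\rho\leq\eta$,
\[
g(\dot{\tilde\gamma},\dot{\tilde\gamma})\leq-c\rho+2\kappa\rho\,g(\partial_r,\dot\gamma)+\kappa^2\rho^2g(\partial_r,\partial_r)\leq(-c+C\kappa)\rho ,
\]
with $C$ independent of $\kappa$ and $\rho_0$. So $\tilde\gamma$ is future timelike if $\kappa$ is small. If $\rho_0>0$ is small, it starts in the open set $\B$. When $\rho$ reaches $\eta$, it is in $\D$. This contradicts the fact that $\B$ is a future set.

The last sentence of the theorem follows from Lemma \ref{drill}.
\end{proof}

The first hypothesis concerns only the interior. It is a strong curvature condition of the kind introduced by Kr\'olak \cite{Kro}, and it holds if $\int\Ric(\dot\gamma,\dot\gamma)\,d\lambda=\infty$ along every null ray of $\B$. The second concerns only late times near the horizon.

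Some hypothesis is necessary. Extremal black holes without trapped surfaces are known to form in gravitational collapse \cite{KU}. The extremal Bardeen metric \cite{Bar} gives an explicit example, in which the cone makes the verification short.

\begin{prop}\label{counter}
There is an admissible, asymptotically flat spacetime on $\setR^4$ with $\B\neq\emptyset$ and $\T=\emptyset$.
\end{prop}

\begin{proof}
Take
\[
g=-\Delta\,dv^2+2\,dv\,dr+r^2g_{S^2},\qquad \Delta=1-\frac{2\mu(r)}{r},\qquad \mu=\frac{mr^3}{(r^2+e^2)^{3/2}},
\]
with $4m=3\sqrt3\,e>0$. Then $\Delta\geq0$, with a single zero at $r_*=\sqrt2\,e$. For metrics of this form, the null energy condition means that $\mu'/r^2$ is nonincreasing, and here $\mu'/r^2=3me^2(r^2+e^2)^{-5/2}$.

Put $t=v-\int_0^r\beta$, where $\beta>0$ is smooth and $\beta\Delta\leq1$, with equality for small and for large $r$. The metric becomes smooth and independent of $t$ on $\setR\times\setR^3$. We have $g(\nabla t,\nabla t)=\beta(\beta\Delta-2)<0$ and the coordinate speed of light is bounded, so $t$ is Cauchy temporal. The past of null infinity is $\D=\{r>r_*\}$, so $\B=\{r<r_*\}$.

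The outgoing spherical light fronts $dr/dv=\Delta/2$ form a continuous nested family which fills the spacetime. Their expansion is a positive multiple of $\Delta$, so each of them bounds an expanding future set $F$. Given a nonempty compact set $K$, the outermost front which meets it satisfies $I^+(K)\subset F$ and $K\not\subset F$. So no compact set is $\C$-trapped, and $\T=\emptyset$. If $K$ meets $\D$, the generators of this front are future complete, which shows that $\D$ is an exterior.
\end{proof}

\section{Stability of trapping under uniform perturbations}\label{stab}

A perturbation which is small in $C^0$ can change the expansion of a given surface by any amount. We show that it nevertheless cannot remove all outer trapped surfaces. Norms are taken with respect to a fixed Riemannian metric.

\begin{thm}\label{stable}
Let $\Omega$ be a trapped domain in a spacetime $(M,g)$, and let $U$ be a relatively compact open neighbourhood of $\Omega$. There is $\eps>0$ with the following property. If $g'$ is an admissible metric on $M$, with $\sup_U|g'-g|<\eps$ and the same time orientation on $U$, then $\Omega$ lies in the trapped region of $g'$. In particular, $g'$ has an outer trapped surface and is future null geodesically incomplete.
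\end{thm}

\begin{proof}
Otherwise there are admissible metrics $g_j$, converging uniformly to $g$ on $U$, whose trapped regions do not contain $\Omega$. Proposition \ref{alt} gives expanding future sets $F_j$ for $g_j$, which contain $I^+_{g_j}(\Omega)$ but not $\Omega$. Let $F$ be a limit of the sets $F_j\cap U$ given by Lemma \ref{compact}. It does not contain $\Omega$, and it contains every point reached from $\Omega$ by a $g$-timelike curve in $U$. If $\Omega\subset\{t=0\}$ and $V=U\cap\{t<s\}$ with $s>0$ small, it therefore contains $I^+(\Omega)\cap V$.

In a small chart, choose a basis of future $g$-timelike vector fields. They are $g_j$-timelike for large $j$, so the derivatives of $\one_{F_j}$ along them are nonnegative measures. Their masses are locally bounded uniformly in $j$, as one sees by testing with a fixed cut-off. Hence $\partial_a\one_{F_j}\to\partial_a\one_F$ weakly as measures. In the chart, axiom $(b)$ for $g_j$ reads
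\[
\int\sqrt{|\det g_j|}\;g_j^{ab}\,\partial_b\varphi\;d(\partial_a\one_{F_j})\geq0 .
\]
The coefficients converge uniformly, so the inequality passes to the limit, and $\one_F\in\C(U)$ for $g$. Proposition \ref{trap} gives $\Omega\subset F$, a contradiction.

Incompleteness follows by Penrose's argument \cite{Pen}. If $g'$ were future null complete, the boundary of the future of a trapped domain would be compact, which is impossible when the slices are noncompact.
\end{proof}

A closed surface in a slice with both null expansions negative has a thin tubular neighbourhood which is a trapped domain. So the theorem applies to trapped surfaces in the sense of Penrose as well.

\section{Outlook}

The boundary of the trapped region is a horizon in every admissible spacetime, and Theorem \ref{eardley} identifies the only obstruction to its being the event horizon. The two conditions which remove this obstruction are hypotheses on the spacetime. We have not derived them from the field equations, and proving that generic solutions satisfy one of them is a part of the final state and cosmic censorship problems.

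Two more specific questions remain open. The restriction $n\leq8$ enters only through the smoothness in Theorem \ref{mots}, and we do not know whether Theorem \ref{main} holds in higher dimensions. Also, Theorem \ref{stable} suggests that $C^0$ convergence could suffice in Definition \ref{settle}, but our red-shift argument uses one derivative of the metric.

\appendix
\section*{Appendix: Backward light fronts and thin tubes}

The first computation is the area theorem in the form required by axiom $(b)$. It is the only place in Section \ref{cone} where the energy condition is used.

\begin{lemma}\label{area}
Let $\Sigma$ be a slice of an admissible spacetime, let $\varphi\in C_c^\infty(I^-(\Sigma))$ be nonnegative, and put $Q=J^+(\supp\varphi)\cap\Sigma$. There is a constant $C_\varphi$ with the following property. If $\eps\geq0$, if $E\subset\Sigma$ is a domain with $\theta\geq-\eps$ on $\partial E\cap Q$, and if $F$ is the set of points enclosed by $E$, then
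\[
\int_F\Box\varphi\leq C_\varphi\,\eps .
\]
\end{lemma}

\begin{proof}
Let $O$ be the closure of $\Sigma\setminus E$. In $I^-(\Sigma)$, the boundary of $F$ is the Lipschitz hypersurface $H=J^-(O)\setminus I^-(O)$. Each of its points lies on a geodesic
\[
\Phi(x,s)=\exp_x\big(-s(N+\nu)\big),\qquad x\in\partial E .
\]
Such a geodesic lies in $H$ for $s$ in an initial interval, whose length $c(x)\in[0,\infty]$ is a Borel function of $x$. On $\{0<s<c(x)\}$, the map $\Phi$ is injective and has no focal point, since beyond a crossing or a focal point the geodesic enters $I^-(O)$. The graph of $c$ has measure zero, and so has its image in $H$.

Put $L=-\partial_s\Phi$. Let $A(x,s)>0$ be the area Jacobian of $\Phi(\cdot,s)$, so that $\partial_sA=-\theta A$, where $\theta(x,s)$ is the expansion along $L$. The divergence theorem and the area formula give, for every smooth field $X$ with compact support in $I^-(\Sigma)$,
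\begin{equation}\label{flux}
\int_F\dv X=\int_{\partial E}\int_0^{c(x)}g(X,L)\,A\;ds\,dx .
\end{equation}
The orientation is fixed by noting that both sides are nonpositive when $X$ is future causal.

The Raychaudhuri equation and the energy condition give $\theta(x,s)\geq\theta(x,0)$, which is at least $-\eps$ on the geodesics meeting $\supp\varphi$. Take $X=\nabla\varphi$ in \eqref{flux} and integrate by parts in $s$. The boundary term vanishes at $s=0$ and is nonpositive at $s=c(x)$. Hence
\[
\int_F\Box\varphi\leq-\iint\varphi\,\theta A\;ds\,dx\leq\eps\iint\varphi A\;ds\,dx .
\]

It remains to bound the last integral independently of $E$. Let $t$ be temporal. The null directions over $\supp\varphi$ form a compact set, and each of the corresponding geodesics reaches $\Sigma$, where $g(L,N)=-1$. So $L(t)\geq c_\varphi>0$ on $\supp\varphi$, with $c_\varphi$ independent of $E$. Taking $X=\varphi\nabla t$ in \eqref{flux}, we obtain
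\[
c_\varphi\iint\varphi A\;ds\,dx\leq\int_M|\dv(\varphi\nabla t)| . \qedhere
\]
\end{proof}

The second computation brings an outer trapped surface to any point inside it. Thin tubes were used for this purpose by Ben-Dov \cite{BD}, and the bending argument is that of Lawson and Michelsohn \cite{LM}.

\begin{lemma}\label{drill}
In an admissible spacetime, every point $p$ of a trapped domain $\Omega\subset\Sigma$ lies on the boundary of a trapped domain whose complement in $\Sigma$ has no relatively compact component.
\end{lemma}

\begin{proof}
Add to $\Omega$ the relatively compact components of its complement, and push the boundary slightly outwards. We may thus assume that there are no such components and that $p$ is interior. Join $\partial\Omega$ to $p$ by an embedded arc in $\Omega$, orthogonal to $\partial\Omega$ at its foot. Choose coordinates $(s,y)\in\setR\times\setR^{n-2}$ around it, in which the arc lies on the axis $y=0$, the domain is $\{s\geq0\}$, and the induced metric is Euclidean along the axis. Put $\rho=|y|$.

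We remove from $\Omega$ a rotationally symmetric finger. Its profile, parametrized by Euclidean length, satisfies $\rho'=-\cos\alpha$ and $s'=\sin\alpha$, with $0\leq\alpha\leq\pi/2$. The expansion of the new boundary is
\[
\theta=\alpha'-(n-3)\frac{\sin\alpha}{\rho}+O(\rho)\Big(|\alpha'|+\frac{\sin\alpha}{\rho}\Big)+b ,
\]
where $b$ is a smooth function of the point and of the unit normal. At the foot, for $\alpha=0$, it equals the expansion $-c<0$ of $\partial\Omega$. So $b\leq-c+C(\rho+s+\sin\alpha)$. Since $n\geq4$, it follows that for small $\rho_0$ we have $\theta<0$ whenever
\[
\rho\leq\rho_0,\qquad s\leq3\rho_0,\qquad 0\leq\alpha'\leq\max\Big\{\frac c4,\ \frac{\sin\alpha}{2\rho}\Big\}.
\]

Start from $\rho=\rho_0$ and $s=\alpha=0$, and take $\alpha'=c/4$ on a short interval. Then take $\alpha'=\sin\alpha/(2\rho)$, which gives $\sin\alpha=(\rho_1/\rho)^{1/2}$ for some $\rho_1\in(0,\rho_0)$. The angle reaches $\pi/2$ at $\rho=\rho_1$, while $s$ increases by at most $2\sqrt{\rho_0\rho_1}\leq2\rho_0$. The jumps of $\alpha'$ can be smoothed without losing the strict inequality, because $\theta$ is affine in $\alpha'$.

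Continue with a cylinder along the arc. Close it with a fixed smooth convex cap of positive mean curvature, rescaled to the radius of the cylinder, and adjust the length so that the tip is $p$. On these two pieces $\theta\leq-c'/\rho_0+C$ for some $c'>0$, which is negative if $\rho_0$ is small. The finger is attached to the old complement, so it creates no new component.
\end{proof}

\begin{thebibliography}{99}

\bibitem{HE}
S. W. Hawking and G. F. R. Ellis, {\it The large scale structure of space-time}, Cambridge University Press, 1973.

\bibitem{Wald}
R. M. Wald, {\it General Relativity}, University of Chicago Press, 1984.

\bibitem{KH}
M. Kriele and S. A. Hayward, {\it Outer trapped surfaces and their apparent horizon}, J. Math. Phys. 38 (1997) 1593--1604.

\bibitem{AM}
L. Andersson and J. Metzger, {\it The area of horizons and the trapped region}, Comm. Math. Phys. 290 (2009) 941--972.

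\bibitem{Eich}
M. Eichmair, {\it The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009) 551--583.

\bibitem{AMMS}
L. Andersson, M. Mars, J. Metzger and W. Simon, {\it The time evolution of marginally trapped surfaces}, Class. Quantum Grav. 26 (2009) 085018.

\bibitem{Eard}
D. M. Eardley, {\it Black hole boundary conditions and coordinate conditions}, Phys. Rev. D 57 (1998) 2299--2304.

\bibitem{SK}
E. Schnetter and B. Krishnan, {\it Nonsymmetric trapped surfaces in the Schwarzschild and Vaidya spacetimes}, Phys. Rev. D 73 (2006) 021502.

\bibitem{BD}
I. Ben-Dov, {\it Outer trapped surfaces in Vaidya spacetimes}, Phys. Rev. D 75 (2007) 064007.

\bibitem{BenSen}
I. Bengtsson and J. M. M. Senovilla, {\it Region with trapped surfaces in spherical symmetry, its core, and their boundaries}, Phys. Rev. D 83 (2011) 044012.

\bibitem{FE}
N. Franco and M. Eckstein, {\it An algebraic formulation of causality for noncommutative geometry}, Class. Quantum Grav. 30 (2013) 135007.

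\bibitem{CDGH}
P. T. Chru\'sciel, E. Delay, G. J. Galloway and R. Howard, {\it Regularity of horizons and the area theorem}, Ann. Henri Poincar\'e 2 (2001) 109--178.

\bibitem{Ming}
E. Minguzzi, {\it Area theorem and smoothness of compact Cauchy horizons}, Comm. Math. Phys. 339 (2015) 57--98.

\bibitem{Grom}
M. Gromov, {\it Plateau--Stein manifolds}, Cent. Eur. J. Math. 12 (2014) 923--951.

\bibitem{Lib}
J. Libson, J. Mass\'o, E. Seidel, W.-M. Suen and P. Walker, {\it Event horizons in numerical relativity: methods and tests}, Phys. Rev. D 53 (1996) 4335--4350.

\bibitem{MRS}
A. Mondino, V. Ryborz and C. S\"amann, {\it Stability of synthetic timelike Ricci bounds under $C^0$-limits and applications to impulsive gravitational waves}, arXiv:2605.03172.

\bibitem{CMM}
F. Cavalletti, D. Manini and A. Mondino, {\it On the geometry of synthetic null hypersurfaces}, arXiv:2506.04934.

\bibitem{BS05}
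A. N. Bernal and M. S\'anchez, {\it Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Comm. Math. Phys. 257 (2005) 43--50.

\bibitem{BS06}
A. N. Bernal and M. S\'anchez, {\it Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math. Phys. 77 (2006) 183--197.

\bibitem{AEM}
L. Andersson, M. Eichmair and J. Metzger, {\it Jang's equation and its applications to marginally trapped surfaces}, Contemp. Math. 554 (2011) 13--45.

\bibitem{Kro}
A. Kr\'olak, {\it Towards the proof of the cosmic censorship hypothesis}, Class. Quantum Grav. 3 (1986) 267--280.

\bibitem{KU}
C. Kehle and R. Unger, {\it Gravitational collapse to extremal black holes and the third law of black hole thermodynamics}, arXiv:2211.15742.

\bibitem{Bar}
J. M. Bardeen, {\it Non-singular general-relativistic gravitational collapse}, in Proceedings of GR5, Tbilisi, 1968.

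\bibitem{Pen}
R. Penrose, {\it Gravitational collapse and space-time singularities}, Phys. Rev. Lett. 14 (1965) 57--59.

\bibitem{LM}
H. B. Lawson and M.-L. Michelsohn, {\it Embedding and surrounding with positive mean curvature}, Invent. Math. 77 (1984) 399--419.

\end{thebibliography}
\end{document}
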